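\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\Hit}{\mathrm{Hit}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\at}{at}
\DeclareMathOperator{\tr}{tr}

\title{The length spectrum compactification of a Hitchin component is a closed ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
We determine the topology of the length spectrum compactification of the space of convex projective structures on a closed surface and, more generally, of every $PSL_n(\R)$ Hitchin component. When lengths take values in the Weyl chamber, the compactification is a closed ball, as it is for Teichm\"uller space. The boundary points are length spectra of actions on tropical projective spaces over the field $\R((\mathsf t^{\R}))$, and they are all given by piecewise linear formulas in finitely many parameters. Different parameters can give the same spectrum. The main step is an averaging construction showing that the fibres are cell-like. We also show that the compactification of the space of convex projective structures by the scalar Hilbert length is not a ball with that space as its interior.
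\end{abstract}

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g\geq 2$, let $\Gamma=\pi_1(S)$ and let $n\geq 2$. We write $\Hit$ for the Hitchin component of the character variety of $\Gamma$ in $PSL_n(\R)$. It is a cell of dimension $N=(2g-2)(n^2-1)$. For $n=2$ it is Teichm\"uller space, and for $n=3$ it is the space of marked convex projective structures on $S$ (see \cite{CG93}).

Alessandrini compactified the space of convex projective structures on a closed manifold by means of Hilbert lengths. He proved in \cite{Al08} that each point of the cone over the boundary is the length spectrum of an action on a tropical projective space over $\R((\mathsf t^{\R^r}))$, where $r$ is the dimension of the parameter space. Parreau \cite{Pa12} obtained actions on buildings for general character varieties, using lengths with values in a Weyl chamber. These theorems interpret the boundary points one at a time, and they do not say which space the points form. For $n=2$ the answer is Thurston's theorem that the compactification is a closed ball \cite{Th88}. The problem of extending his picture to higher rank is discussed in \cite[sec.~11]{Wi18}.

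Boundary points have since been studied through the real spectrum (\cite{BIPP23}, \cite{Fl22}), non-archimedean Hilbert geometry (\cite{FP25}) and geodesic currents (\cite{BIPP19}, \cite{Re25}). For punctured surfaces, Fock and Goncharov \cite{FG06} defined a sphere of tropical points. Tropical coordinates are related to buildings and to length spectra in \cite{Le16}, \cite{Pa22} and \cite{Ma19}. To our knowledge, the topology of the length spectrum compactification of $\Hit$ had not been determined for any $n\geq 3$. The closest results concern products of copies of $PSL_2(\R)$, where the parameter space is a product of Teichm\"uller spaces. There the boundary is a sphere \cite{BIPP21}, and a closed ball compactification for two factors is given in \cite{MOT24}.

We prove that, \emph{for every $n\geq2$ and every $g\geq2$, the Weyl chamber length compactification of $\Hit$ is a closed ball of dimension $N$ with interior $\Hit$} (theorem \ref{teo:ball}). For convex projective structures the boundary is thus a sphere of dimension $16g-17$. Along the way we identify the cone over the boundary with the set of all length spectra of Hitchin representations over the rank one field $\R((\mathsf t^\R))$ (theorem \ref{teo:cone}). The vector valued length is needed: the ball theorem is false for the Hilbert length alone (proposition \ref{prop:hilbert}). All these results are about surfaces, and we prove nothing about manifolds of higher dimension.

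A small change in the coordinates of Bonahon and Dreyer \cite{BD14} makes all trace functions subtraction-free, and this gives a map from a closed ball onto the compactification. The difficulty is that it need not be injective. For instance, a closed curve crosses a separating curve equally often in the two directions, so lengths see only the symmetric part of a large bending along it. We therefore study the fibres. We describe a tropical curve of flags by weight functions on the circle. If two curves have the same length spectrum, we show that every average of their weights is again an equivariant curve with that spectrum. Hence the fibres are cell-like, and Edwards' approximation theorem can be applied.

The paper is organized as follows. Section \ref{sec:first} recalls length spectra and currents and develops some tropical matrix algebra. In section \ref{sec:conf} we define tropical configurations of flags and construct the map from the ball. In section \ref{sec:weights} we introduce the weights, and in section \ref{sec:average} we average them. Section \ref{sec:boundary} contains the main theorems.

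\section{First definitions}\label{sec:first}

\subsection{Length spectra and currents}\label{sub:currents}

We fix an auxiliary hyperbolic metric on $S$, and write $z<x<y$ for the cyclic order on the circle $\partial\Gamma$. The fundamental weights identify the Cartan subspace of $SL_n$ with $\fa=\R^{n-1}$, with canonical basis $\varepsilon_i$. The simple roots are then $\alpha_i(v)=2v_i-v_{i-1}-v_{i+1}$, where $v_0=v_n=0$. We put $\alpha(v)=(\alpha_i(v))_i$ and $|v|=\sum|v_k|$. The constants in $O(\cdot)$ depend only on $n$.

Let $\rho\in\Hit$. By \cite{La06} and \cite{FG06} it has an equivariant positive curve of flags on $\partial\Gamma$, and for $\gamma\neq1$ a lift of $\rho(\gamma)$ to $SL_n(\R)$ has eigenvalues $\lambda_1>\dots>\lambda_n>0$. The \textbf{length spectrum} $L^\rho:\Gamma\to\fa$ is $L^\rho_k(\gamma)=\log(\lambda_1\cdots\lambda_k)$. The \textbf{Weyl chamber length compactification} $X$ is the closure of $\Hit$ in $(\Hit\cup\{\infty\})\times\mathbb P(\fa^\Gamma)$, where the first factor is the one point compactification. We denote by $Y=X\setminus\Hit$ its boundary, and by $C(Y)\subset\fa^\Gamma$ the cone over $Y$, origin included.

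A \textbf{current} is a $\Gamma$-invariant Radon measure on the ordered pairs of distinct points of $\partial\Gamma$. A \textbf{box} is a product $I\times J=[z,z']\times[x,y]$ with $z<z'<x<y$. The \textbf{lines} through $t\in\partial\Gamma$ are the sets of pairs with first, respectively second, entry $t$.

\begin{lemma}\label{lem:rec}
For any current, almost every point of a Borel set is sent back into that set by infinitely many elements of $\Gamma$. Hence a line carries no mass, apart from at most one atom, located at the axis of an element of $\Gamma$.
\end{lemma}

\begin{proof}
The first claim is Poincar\'e recurrence for the associated finite measure, invariant under the geodesic flow. Apply it to a compact subset of a line through $t$. The elements obtained fix $t$, so they lie in a cyclic group, and only its axis can return infinitely often.
\end{proof}

Let $F_x^k\in\Lambda^k\R^n$ represent the $k$-dimensional subspace of the flag of $\rho$ at $x$. Put $K_k(z,x)=\log|F_z^k\wedge F_x^{n-k}|$ and
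\begin{equation}\label{eq:mu}
\mu(I\times J)=K(z,x)+K(z',y)-K(z,y)-K(z',x)\in\fa .
\end{equation}
By positivity every $\mu_k$ is nonnegative. By \cite{MZ19}, $\sum_k\mu_k$ defines a flip-invariant current $\nu^\rho$ with intersection numbers $i(\nu^\rho,\gamma)=2|L^\rho(\gamma)|$. Suppose that $L^{\rho_m}/m\to L$. By \cite{Bo88} and \cite{Ot90}, $\nu^{\rho_m}/m$ converges to the unique flip-invariant current $\nu_L$ with $i(\nu_L,\gamma)=2|L(\gamma)|$ for all $\gamma$.

\subsection{Tropical totally nonnegative matrices}

Let $\F=\R((\mathsf t^\R))$ be the real closed field of Hahn series, and let $\tau:\F\to\R\cup\{-\infty\}$ be minus its valuation. The \textbf{tropicalization} of a totally nonnegative matrix over $\F$ is the family $h=(h_{A,B})$ of the values of $\tau$ on \emph{all} its minors. By the Cauchy--Binet formula these families multiply by the rule $(hh')_{A,B}=\max_C(h_{A,C}+h'_{C,B})$. Inequalities, limits and estimates are understood minor by minor. An estimate $h=h'+O(\epsilon)$ includes that $-\infty$ occurs in the same places. The product is continuous, and it is monotone and $1$-Lipschitz in each factor.

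The \textbf{letters} $\sx_i(a)$ and $\sy_i(a)$, of \textbf{index} $i$ and \textbf{weight} $a$, are the tropicalizations of the elementary matrices with entry $\mathsf t^{-a}$ in position $(i,i+1)$ and $(i+1,i)$ respectively. A letter of weight $-\infty$ is the identity. For $v\in\fa$, let $D(v)$ be the diagonal element whose leading principal minors are the $v_k$. Letters $\sx_i$ and $\sy_j$ commute if $i\neq j$, and a $2\times2$ computation gives
\begin{equation}\label{eq:rules}
\begin{gathered}
\sy_i(b)\sx_i(a)=\sx_i(a-\kappa)D(-\kappa\varepsilon_i)\sy_i(b-\kappa),\qquad \kappa=\max(0,a+b),\\
D(v)\sx_i(a)=\sx_i(a+\alpha_i(v))D(v),\qquad \sy_i(b)D(v)=D(v)\sy_i(b+\alpha_i(v)).
\end{gathered}
\end{equation}

A \textbf{move} of index $i$ replaces $i$ by $i+1$ in a subset of $\{1,\dots,n\}$ containing $i$ and not $i+1$. We write $A\leq B$ if moves lead from $A$ to $B$. Fewer than $n^2$ moves are used, and the number of moves of each index depends only on $A,B$. The $(A,B)$ minor of a product of letters $\sx_i$ is the largest total weight of a subsequence of letters which moves $A$ to $B$. In particular the entry $(i,i+1)$ is the largest weight of index $i$.

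For $w\in(\R\cup\{-\infty\})^{n-1}$ and $A\leq B$, let $w(A,B)$ be the sum of $w_i$ over the moves from $A$ to $B$. These numbers are the minors of the largest product $e(w)$ of letters $\sx_i(w_i)$. We write $f(w)$ for its transpose.

Let $\cU$ be the set of tropicalizations of totally positive upper unitriangular matrices, and put $E_k=\{k+1,\dots,n\}$. We use the following facts (see \cite{Lu94}, \cite{BFZ96}). The elements of $\cU$ are the products of letters $\sx_i$ whose minors with $A\leq B$ are all finite. Each can be written along any reduced word for the longest permutation, and is determined by its minors $h_{A,E_k}$. We call $h_{\{1,\dots,n-k\},E_k}$ the \textbf{corner minors}.

\begin{lemma}\label{lem:absorb}
\begin{enumerate}
\item Let $h,h'\in\cU$. If the sum of the corner minors of $hh'$ exceeds that of $h$ by $\epsilon$, then $h\leq hh'\leq h+\epsilon$. The same holds for $h'h$.
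\item A product $hD(v)h^-$, with $h$ and the transpose of $h^-$ in $\cU$, determines its three factors.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first claim it is enough to multiply by one letter $\sx_i(a)$ at a time. Write $h=h_0\sx_i(c)$ along a reduced word. Then $h\sx_i(a)=h_0\sx_i(\max(a,c))$, so each minor grows by at most $\max(a-c,0)$. The corner minor of $h_0$ with columns $E_i$ is $-\infty$, so that corner minor of $h$ grows by exactly this amount.

For the second claim, the $(E_k,E_k)$ minor of the product is $-v_k$. Its $(A,E_k)$ and $(E_k,A)$ minors are $h_{A,E_k}-v_k$ and $h^-_{E_k,A}-v_k$.
\end{proof}

The next lemma is a form of the tropical Robinson--Schensted--Knuth recursion (compare \cite{NY04}).

\begin{lemma}\label{lem:exchange}
Let $h=\sx_{i_1}(a_1)\cdots\sx_{i_l}(a_l)$ and $h^-=\sy_{j_m}(b_m)\cdots\sy_{j_1}(b_1)$. Define recursively $M(p,q)=\sum_{p'\leq p,\,q'\leq q}\kappa_{p'q'}\varepsilon_{i_{q'}}$, where $\kappa_{pq}=0$ if $j_p\neq i_q$, and otherwise
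$$\kappa_{pq}=\max\bigl(0,\ a_q+b_p-\tfrac12\alpha_{i_q}(M(p-1,q)+M(p,q-1))\bigr).$$
Then $h^-h=\tilde h\,D(-M(m,l))\,\tilde h^-$, where $\tilde h$ and $\tilde h^-$ are the same products with the weights
$$a_q-\tfrac12\alpha_{i_q}(M(m,q-1)+M(m,q)),\qquad b_p-\tfrac12\alpha_{j_p}(M(p-1,l)+M(p,l)).$$
In particular $M_k(m,l)=(h^-h)_{E_k,E_k}$. Erasing a letter whose numbers $\kappa$ all vanish does not change the other numbers $\kappa$.
\end{lemma}

\begin{proof}
Move $\sy_{j_1},\sy_{j_2},\dots$ in turn to the right by (\ref{eq:rules}), and collect the diagonal factors in the middle. The number $\kappa_{pq}$ is the one produced when the $p$-th letter of $h^-$ passes the $q$-th letter of $h$. The last claim can be read from the recursion.
\end{proof}

\begin{lemma}\label{lem:idem}
Fix $\mu\in\fa$. Fix also the positions in which $w$ and $\tilde w$ equal $-\infty$, the same for both, and likewise for $v$ and $\tilde v$. Then the solutions $(v,w,\tilde v,\tilde w)$ of
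\begin{equation}\label{eq:idem}
f(v)\,e(w)=e(\tilde w)\,D(-\mu)\,f(\tilde v)
\end{equation}
form a convex set.
\end{lemma}

\begin{proof}
Take a solution and put $b=v+w$. If $w_k=-\infty$, the $(E_k,E_k)$ minors give $\mu_k=0$. Now let $\{p,\dots,p'-1\}$ be a maximal interval of indices where $w$ is finite, and put $\delta=w-\tilde w$ on it. For $k$ in this interval, let $A_0$ be the least set with $w(A_0,E_k)$ finite. It meets $\{p,\dots,p'\}$ in $\{p,\dots,l\}$, where $l=p+p'-k-1$. For $A_0\leq A\leq E_k$, the $(A,E_k)$ minors in (\ref{eq:idem}) give
$$\max_{A_0\leq C\leq A}b(C,A)=\mu_k-\delta(A,E_k).$$
Taking $A=A_0$ we find $\mu_k=\delta(A_0,E_k)$, so the right hand side equals $\delta(A_0,A)$.

Obtain $A$ from $A_0$ by the moves $l,l+1,\dots,l'$. Then
$$\max(0,\ b_{l'},\ b_{l'-1}+b_{l'},\ \dots,\ b_l+\dots+b_{l'})=\delta_l+\dots+\delta_{l'}.$$
As $k$ runs through the interval, so does $l$. The case $l'=l$ therefore gives $\delta_l=\max(0,b_l)$ for all $l$. It follows that if $b_l>0$, then $b_{l'}\geq0$ for all $l'\geq l$ in the interval. The moves $l,l-1,\dots,l'$ give the same for $l'\leq l$. The moves from $A_0$ to $E_k$ use every index of the interval. Hence, on the whole interval, either $b_k\geq0$ and $\mu_k>0$, or $b_k\leq0$ and $\mu_k=0$.

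Thus $b\geq0$ on the set $\{k:\mu_k>0\}$, $b\leq0$ outside it, and $b=-\infty$ at the outside indices adjacent to it. These conditions are convex. The $(A,B)$ minor of $f(v)e(w)$ is $\max_{C\leq A,B}(v(C,A)+w(C,B))$. Under these conditions, an optimal $C$ is obtained from the greatest lower bound of $A$ and $B$ by undoing all possible moves whose index $k$ has $\mu_k>0$. This $C$ does not depend on the solution. So the left side of (\ref{eq:idem}) is affine along the segment joining two solutions.

Finally, (\ref{eq:idem}) is equivalent to $e(\tilde w)f(\tilde v+\alpha(\mu))=f(v)D(\mu)e(w-\alpha(\mu))$. After reversing the order of the basis, this has the form (\ref{eq:idem}) again. So the right side of (\ref{eq:idem}) is affine along the segment too.
\end{proof}

\section{Tropical configurations of flags}\label{sec:conf}

\subsection{Definition}

A \textbf{decorated flag} $F$ is a basis of determinant $\pm1$, taken up to upper unitriangular changes. We write $F^k$ for the wedge of its first $k$ vectors. Let $Z\subset\partial\Gamma$. A \textbf{configuration} $P$ on $Z$ is a family of real numbers $\Delta_{abc}(x,y,z)$, with $a,b,c\geq0$ and $a+b+c=n$, which on every finite subset of $Z$ has the form
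$$\Delta_{abc}(x,y,z)=\tau(F_x^a\wedge F_y^b\wedge F_z^c)$$
for a positive tuple of decorated flags over $\F$.

Changing the decorations adds $\zeta_a(x)+\zeta_b(y)+\zeta_c(z)$ for some $\zeta:Z\to\fa$. We call this a \textbf{rescaling}. Its values on a triple are linear functions of its effect on that triple. Indeed, if the effect is zero, the three vectors coincide and satisfy $\zeta_a+\zeta_b=\zeta_{a+b}$ and $\zeta_n=0$, so they vanish.

We recall from \cite{FG06} that a positive tuple of flags, viewed as a triangulated polygon, is freely parametrized by the triple ratios of the triangles and the double ratios of the diagonals. We call both of them \textbf{ratios}. The determinants $F_x^a\wedge F_y^b\wedge F_z^c$ are, up to sign, subtraction-free in those of the triangles. A monomial in them which is independent of the decorations is subtraction-free in the ratios. Tropically these formulas are piecewise linear, hence Lipschitz, and the ratios determine $P$ up to rescaling.

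For a configuration put $K_k(z,x)=\tau(F_z^k\wedge F_x^{n-k})$, and define $\mu$ by (\ref{eq:mu}). Let $\cE(z,x)$ be the basis representing $F_z$ which, read backwards, spans the flag of $F_x$. For $z<z'<x<y$ and suitable signs, positivity says that $\cE(z,x)^{-1}\cE(z,y)$ and $\cE(z',x)^{-1}\cE(z,x)$ are totally positive triangular matrices. We denote their tropicalizations by $H_z(x,y)\in\cU$ and $W_x(z,z')$. A rescaling conjugates $H_z$ by $D(-\zeta(z))$. Comparing $\cE(z,x)$ with $\cE(x,z)$ gives
\begin{equation}\label{eq:W}
W_x(z,z')=D(-K(z',x))\,V_x(z,z')\,D(K(z,x)),
\end{equation}
where $V_x(z,z')$ is the image of $H_x(z,z')$ under the anti-homomorphism $\sx_i(a)\mapsto\sy_{n-i}(a)$. We have $H_z(x,y)H_z(y,y')=H_z(x,y')$ and
\begin{equation}\label{eq:flat}
W_x(z,z')\,H_z(x,y)=H_{z'}(x,y)\,W_y(z,z').
\end{equation}
Conversely, fix $z$. By lifting to $\F$, any function $K(z,\cdot)$ and any multiplicative family $H_z(x,y)\in\cU$ come from exactly one configuration.

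Boxes have their corners in $Z$ unless we say otherwise. The box $I\times J$ is \textbf{normalized} if $K(z,\cdot)=0$ on $J$ and $K(\cdot,x)=0$ on $I$. This can be arranged by a rescaling with $\zeta(z)=0$. Then (\ref{eq:flat}) reads $V_xH_z=H_{z'}D(-\mu(I\times J))V_y$.

\begin{lemma}\label{lem:box}
Let $I\times J$ be a normalized box, and $\mu=\mu(I\times J)$.
\begin{enumerate}
\item $H_{z'}(x,y)=H_z(x,y)+O(|\mu|)$ and $V_y(z,z')=V_x(z,z')+O(|\mu|)$.
\item We have $\mu_i\geq0$. The number $H_z(x,y)_{i,i+1}+V_x(z,z')_{i+1,i}$ is at most $\mu_i$, and it is at least $-O(|\mu|)$ if $\mu_i>0$.
\item For $z<x'<x<y<y'$, with no normalization,
\begin{align*}
H_z(x,y)&\leq H_z(x,y')\leq H_z(x,y)+|\mu([z,x]\times[y,y'])|,\\
H_z(x,y)&\leq H_z(x',y)\leq H_z(x,y)+|\mu([x',x]\times[y,z])|.
\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
Apply lemma \ref{lem:exchange} to $V_xH_z$. By lemma \ref{lem:absorb}(2) the three factors obtained are $H_{z'}$, $D(-\mu)$ and $V_y$, and this gives (1). The number in (2) is one of the terms in the maximum $\mu_i=(V_xH_z)_{E_i,E_i}$. If $\mu_i>0$, some $\kappa_{pq}$ of index $i$ is positive, which gives the lower bound. The corner minors of $H_z(x,y)$ are $K_k(x,y)-K_k(x,z)-K_k(z,y)$, so (3) follows from lemma \ref{lem:absorb}(1).
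\end{proof}

\subsection{Coordinates}

Let $\cP$ be a pants decomposition. From now on $Z$ is the set of endpoints of the lifts of its curves, which is dense in $\partial\Gamma$. Cut each pair of pants into two ideal triangles, each spiralling to all three boundary curves.

By \cite{BD14}, $\Hit$ is parametrized by the logarithms of the ratios of these triangles and their sides, together with $n-1$ \textbf{twist coordinates} for each $c\in\cP$. The latter are logarithms of double ratios of the endpoints of a lift of $c$ and of one nearby vertex on each side. Changing them amounts to bending along $c$. Each number $\alpha_i(L^\rho(c))$ is given by two linear forms in the other parameters, one for each side of $c$. The only constraints are that the two forms are equal and positive. By \cite{Zh15}, the numbers $\alpha_i(L^\rho(c))$, the twist coordinates and some of the remaining parameters, called internal, are a system of linear coordinates.

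We replace each $\alpha_i(L^\rho(c))$ by
$$r_i(c)=\log\bigl(e^{\alpha_i(L^\rho(c))}-1\bigr).$$
This gives a homeomorphism $\R^N\ni u\mapsto\rho(u)\in\Hit$. A function on $\Hit$ is \textbf{subtraction-free} if it is built from the $e^{u_j}$ by sums, products and rational powers. Its logarithm is then at bounded distance from a homogeneous piecewise linear function of $u$, its tropicalization.

\begin{proposition}\label{prop:sf}
All ratios of the flags at points of $Z$, and all functions $|\tr\Lambda^k\rho(\gamma)|$, are subtraction-free.
\end{proposition}

\begin{proof}
Call a polygon with vertices in $Z$ good if its ratios are subtraction-free. Consider one side of a lift of $c\in\cP$. We can name its endpoints $z,\bar z$ so that the nearby triangles form a fan $(z,x_j,x_{j+1})$ with $x_j\to\bar z$. We also write $c$ for the generator of the stabilizer with attracting point $\bar z$. Suppose that $z<x_j<\bar z$, the other case being symmetric.

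Consider the real matrices $h=\cE(z,x_j)^{-1}\cE(z,cx_j)$ and $G=\cE(z,x_j)^{-1}\cE(z,\bar z)$. For a suitable decoration at $z$ the nonzero minors of $h$ are subtraction-free. By equivariance $G=h\,dGd^{-1}$, where $d$ is diagonal with the eigenvalues of $\rho(c)$ in increasing order. Hence for $A<B$
\begin{equation}\label{eq:fan}
(1-d_A/d_B)\,G_{A,B}=\sum_{A<C\leq B}h_{A,C}\,(d_C/d_B)\,G_{C,B},
\end{equation}
where $d_A=\prod_{i\in A}d_i$. Now $d_B/d_A$ is a nonempty product of factors $1+e^{r_i(c)}$, so $1-d_A/d_B$ is subtraction-free. By descending induction on $A$, so is $G_{A,B}$. Thus the polygons $(z,x_i,\dots,x_j,\bar z)$ are good. So is the union of two of them on opposite sides of the lift. Indeed a double ratio of $(z,\bar z,x,x')$ is a function of $x$ divided by a function of $x'$. It therefore differs from the one defining the twist coordinate by factors computed on one side only.

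Given a finite subset of $Z$, join a base triangle by geodesic segments to the lifts ending at its points. The segments meet finitely many lifts of curves of $\cP$. Along these lifts, replace the tails of the fans by thin triangles $(z,x_j,\bar z)$. The segments are then covered by finitely many triangles, any two adjacent ones forming a good quadrilateral. Their union is a good polygon whose vertices include the given set.

For $\gamma\neq1$ choose a box with $(z,y)=\gamma(z',x)$. In the basis $\cE(z',x)$ the matrix of $\pm\rho(\gamma)$ is the totally positive matrix $\cE(z',x)^{-1}\cE(z,y)$ times a diagonal matrix. The latter is found by comparing a third flag with its image, so its entries are positive and subtraction-free. Hence all minors of the product are subtraction-free, and $\tr\Lambda^k$ is a sum of minors.
\end{proof}

Let $L_{u,k}(\gamma)$ be the tropicalization of $|\tr\Lambda^k\rho(\gamma)|$. The eigenvalues are positive, so
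\begin{equation}\label{eq:bounded}
L^{\rho(u)}(\gamma)-L_u(\gamma)\ \text{ is bounded in $u$, for each $\gamma$.}
\end{equation}
The functions $e^{u_j}$ give a semi-algebraic bijection of $\Hit$ with $\R_{>0}^N$. By Tarski's transfer principle it extends to the set $\Hit(\F)$ of $\F$-points, together with all the formulas above (compare \cite{Fl22}). Let $\rho_u\in\Hit(\F)$ have coordinates $\mathsf t^{-u_j}$. Then $L_{u,k}(\gamma)=\tau(\lambda_1\cdots\lambda_k)$ for the eigenvalues of $\rho_u(\gamma)$. The flags of $\rho_u$ define, up to rescaling, a configuration $P_u$ on $Z$. Its rescaling invariants are the limits, as $m\to\infty$, of the logarithmic invariants of $\rho(mu)$ divided by $m$.

\subsection{Tame configurations}

A configuration is \textbf{equivariant} if its pull-back by each $\gamma\in\Gamma$ is its rescaling by some function $\beta(\gamma,\cdot)$. In that case
$$R^\gamma_k(z,x)=K_k(z,\gamma x)-K_k(z,x)-\beta_{n-k}(\gamma,x)$$
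is invariant under rescaling. For $P_u$ it equals $\tau(F_z^k\wedge\rho_u(\gamma)F_x^{n-k})-K_k(z,x)$. If $\gamma$ fixes neither $z$ nor $x$, then
\begin{equation}\label{eq:growth}
L_{u,n-k}(\gamma)=\limsup_{m\to\infty}R^{\gamma^m}_k(z,x)/m .
\end{equation}
Indeed $F_z^k\wedge\rho_u(\gamma)^mF_x^{n-k}$ is a linear combination of $m$-th powers of eigenvalues of $\Lambda^{n-k}\rho_u(\gamma)$, and by transversality the largest has a nonzero coefficient.

We call a configuration \textbf{tame} if it is equivariant and each $\mu_k$ extends to a current giving no mass to the lines through points of $Z$. We then write $|\mu|=\sum\mu_k$.

\begin{lemma}\label{lem:tame}
\begin{enumerate}
\item If $L=L_u$ and no curve of $\cP$ is an atom of $\nu_L$, then $P_u$ is tame.
\item Up to rescaling, a tame configuration $P$ equals $P_u$ for exactly one $u$. This $u$ is a linear function of finitely many ratios of $P$.
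\end{enumerate}
\end{lemma}

\begin{proof}
(1) For a closed box $Q$ we have $|\mu(Q)|=\lim\nu^{\rho(mu)}(Q)/m\leq\nu_L(Q)$. By lemma \ref{lem:rec} the lines through $Z$ are $\nu_L$-null. So the additive functions $\mu_k$ extend to measures bounded by $\nu_L$.

(2) Use the notation of the previous proof. The element $H_z(cx,cy)$ is the conjugate of $H_z(x,y)$ by $D(-\beta(c,z))$. The linear forms of \cite{BD14} compute this conjugation from the ratios in one period of the fan. Since $c$ fixes $z$ and $\bar z$, we have $\beta_k(c,z)=-\beta_{n-k}(c,\bar z)$. Hence the forms on the two sides of $c$ agree on $P$. They are nonnegative, because $H_z(c^mx_j,c^{m+1}x_j)\leq H_z(x_j,\bar z)$ for all $m\geq0$. Take their values as the $r_i(c)$, and read the other coordinates of $u$ from the ratios of $P$. As $\alpha_i(L_u(c))=\max(r_i(c),0)$, the configurations $P$ and $P_u$ have the same Bonahon--Dreyer parameters.

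By the proof of proposition \ref{prop:sf}, it remains to check that both satisfy
\begin{equation}\label{eq:limit}
H_z(x_j,\bar z)=\lim_{m\to\infty}H_z(x_j,c^mx_j).
\end{equation}
For $P$ this follows from lemma \ref{lem:box}(3). For $P_u$, denote the left side by $G$ and the right side by $G'$, and tropicalize $h$ and $d$. Then $G'\leq G$ and $G'=h\,dG'd^{-1}$. As all $r_i(c)\geq0$, we have $\tau(1-d_A/d_B)=0$. So (\ref{eq:fan}) gives $G_{A,B}\leq G'_{A,B}$ by descending induction on $A$.

If instead some $r_i(c)$ is negative, then (\ref{eq:fan}) shows that (\ref{eq:limit}) fails for an entry just above the diagonal, so $P_u$ is not tame. This proves uniqueness.
\end{proof}

Let $\mathbb B$ be the compactification of $\R^N$ by its sphere of directions $\partial\mathbb B$.

\begin{corollary}\label{cor:map}
The map $u\mapsto\rho(u)$ extends to a continuous surjection $\pi_\cP:\mathbb B\to X$, which sends the direction of $u$ to $[L_u]\in Y$.
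\end{corollary}

\begin{proof}
By (\ref{eq:bounded}) and compactness we only need that $L_u=0$ implies $u=0$. If $L_u=0$, then $P_u$ is tame with $\mu=0$. By lemma \ref{lem:box}(3), $H_z(x,y)$ does not depend on $x,y$. It is therefore idempotent, hence of the form $e(w)$, hence conjugate to $e(0)$. So $P_u$ and $P_0$ agree up to rescaling, and $u=0$.
\end{proof}

\section{The weights of a tame configuration}\label{sec:weights}

Let $w=(w_i)$ be upper semicontinuous functions from a closed arc $J$ to $\R\cup\{-\infty\}$. A \textbf{word} on $J$ is a finite sequence $(i_1,t_1),\dots,(i_l,t_l)$ with $t_1\leq\dots\leq t_l$ in $J$. Its value is $\sx_{i_1}(w_{i_1}(t_1))\cdots\sx_{i_l}(w_{i_l}(t_l))$. Let $H[w](J)$ be the supremum of the values of all words. This is a last passage formula, of the kind used for continuous paths in \cite{BBO05}.

By semicontinuity the supremum is attained for each minor. Inserting letters does not decrease the value. So one word attains the supremum for all minors, and so does every word containing it. We call such a word \textbf{sufficient}. The element $H[w](J)$ is multiplicative under subdivision of $J$, it is convex in $w$, and it tends to $e(w(t))$ as $J$ shrinks to $t$. We define $V[v](I)$ in the same way, with letters $\sy_i$ multiplied from right to left.

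The \textbf{weights} of a tame configuration are the upper semicontinuous functions
$$w_{z,i}(t)=\inf\{H_z(x,y)_{i,i+1}\ :\ z<x<t<y\},\qquad v_{z,i}=w_{z,n-i},$$
defined for $z\in Z$ and all $t\in\partial\Gamma\setminus\{z\}$.

\begin{proposition}\label{prop:lpp}
For a tame configuration, $H_z(x,y)=H[w_z]([x,y])$ and $V_x(z,z')=V[v_x]([z,z'])$.
\end{proposition}

\begin{proof}
The second formula is a restatement of the first. Subdivide $[x,y]$. On each piece, $H_z$ is a product of letters whose weights are at most its entries $(i,i+1)$. A given minor of $H_z(x,y)$ is a sum of fewer than $n^2$ of these weights. Let the mesh tend to zero, and pass to a subsequence where the indices of these letters are constant and their pieces converge to points. This gives $H_z(x,y)\leq H[w_z]([x,y])$.

For the converse fix $t$. By lemma \ref{lem:rec}, the pairs joining $t$ to one of the two arcs between $z$ and $t$ have no mass. Suppose that it is the arc $[z,t)$. The other case is treated by multiplying on the left. Let $z<x_0<y_1<t<y_2$ and $\epsilon=|\mu|([z,x_0]\times[y_1,y_2])$. Since $\sx_i(w_{z,i}(t))\leq H_z(y_1,y_2)$, lemma \ref{lem:box}(3) gives
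$$H_z(x_0,y_1)\,\sx_i(w_{z,i}(t))\leq H_z(x_0,y_1)+\epsilon .$$
Iterating, $e(w_z(t))\leq H_z(x_0,y_1)+O(\epsilon)$. As $y_1,y_2\to t$ we have $\epsilon\to0$. So $e(w_z(t))\leq H_z(x_0,y_0)$ whenever $x_0<t<y_0$.

By multiplicativity, the value of a word on $[x,y]$ is then at most $H_z(x',y')$, for every arc $[x',y']$ containing $[x,y]$ in its interior. Finally $H_z(x',y')\to H_z(x,y)$ as this arc shrinks, by lemma \ref{lem:box}(3) and tameness.
\end{proof}

\begin{lemma}\label{lem:weights}
Let $I\times J$ be a normalized box and $(s,t)$ any point in it. Put $\delta_t=|\mu|(I\times\{t\})$ and $\delta_s=|\mu|(\{s\}\times J)$.
\begin{enumerate}
\item We have
\begin{align*}
w_{z'}(t)&=w_z(t)-\alpha(\mu(I\times[x,t]))+O(\delta_t),\\
v_y(s)&=v_x(s)-\alpha(\mu([z,s]\times J))+O(\delta_s).
\end{align*}
\item The number $w_{z,i}(t)+v_{x,i}(s)-\alpha_i(\mu([z,s]\times[x,t]))$ is at most $O(\delta_s+\delta_t)$. It is at least $-O(\delta_s+\delta_t)$ if $(s,t)$ is in the support of $\mu_i$.
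\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply lemma \ref{lem:box}(1) to $I\times[y_1,y_2]$ and let $[y_1,y_2]$ shrink to $t$. Normalizing this box requires the rescaling $\zeta(z')=-K(z',y_1)$, which adds $\alpha(K(z',y_1))$ to $w_{z'}$. Moreover $K(z',y_1)\to\mu(I\times[x,t))$. The formula for $v$ is symmetric.

For (2), apply lemma \ref{lem:box}(2) to a box $[z_1,z_2]\times[y_1,y_2]$ shrinking to $(s,t)$. Normalizing it adds $\alpha_i(K(z_1,y_1))$ to the number considered there. As in (1), replacing $z_1$ by $z$ and $y_1$ by $x$ as base points subtracts the same quantity twice, with errors that are $O(\delta_s+\delta_t)$ in the limit.
\end{proof}

\section{Configurations with the same length spectrum}\label{sec:average}

\subsection{Comparison}

In this section we fix $L\in C(Y)\setminus\{0\}$. The determinant argument in the next proof is the one used by Reid \cite[thm.~1]{Re25} for $k=1$.

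\begin{lemma}\label{lem:pants}
There is a pants decomposition none of whose curves is an atom of $\nu_L$.
\end{lemma}

\begin{proof}
Suppose not. Take a pants decomposition and a simple closed curve $a$ crossing all its curves, and apply the powers of the Dehn twist $T_a$. For one of the curves $b$, infinitely many $T_a^jb$ are atoms. They have lifts which cross a fixed lift of $a$ and converge to it. So for every $l$ there are points $z_0<\dots<z_l<x_0<\dots<x_l$ of $\partial\Gamma$ such that each box $Q_j=[z_{j-1},z_j]\times[x_{j-1},x_j]$ has an atom in its interior.

By corollary \ref{cor:map} there are $\rho_m\in\Hit$ with $L^{\rho_m}/m\to L$. Take $l$ large, pass to a subsequence and discard some pairs $z_j,x_j$. We may then assume that, for one $k$, we have $l=\binom nk$ and the masses $\mu_k(Q_j)$ of $\rho_m$ all tend to infinity. The matrix $(F_{z_i}^k\wedge F_{x_j}^{n-k})_{0\leq i,j\leq l}$ has rank at most $l$, so it is singular. On the other hand $\mu_k\geq0$, so removing an inversion from a permutation does not decrease the absolute value of its term in the determinant. Removing the last inversion multiplies it by some $e^{\mu_k(Q_j)}$. For large $m$ the diagonal term thus exceeds the sum of all the others, a contradiction.
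\end{proof}

Fix such a decomposition $\cP$, and put $\Phi=\{u\in\R^N: L_u=L\}$. This set is homeomorphic to $\pi_\cP^{-1}([L])$, and $P_u$ is tame for all $u\in\Phi$. Let $u,u'\in\Phi$ and $P=P_u$, $P'=P_{u'}$. Primes on $\Delta,K,\beta,H,w,v$ refer to $P'$.

\begin{lemma}\label{lem:same}
We can rescale $P'$ so that $K'=K$ and $\beta'=\beta$, and this rescaling is unique up to a constant. Then $w'_{z,i}(t)$ and $w_{z,i}(t)$ are finite for the same $(z,i,t)$, and their difference is uniformly bounded. If $u'\to u$ in $\Phi$, the rescalings can be chosen so that the bound tends to zero.
\end{lemma}

\begin{proof}
We first recover $R$ from $L$, in the spirit of \cite{Ot90} (see also \cite[sec.~2]{Re25}). Define $R$ in the same way for a real Hitchin representation. Evaluating $F^k_{\gamma^-}\wedge\rho(\gamma\eta)F^{n-k}_{(\gamma\eta)^+}$ in two ways gives
$$R^\eta_k(\gamma^-,(\gamma\eta)^+)=L^\rho_{n-k}(\gamma\eta)-L^\rho_{n-k}(\gamma).$$
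Let $z,x\in Z$ with $z\neq x,\eta x$. Choose distinct $\gamma_j$ with $\gamma_j^-\to z$ and $\gamma_j^+\to x$, so that $(\gamma_j\eta)^+\to x$. For $\gamma=\gamma_j$, the left side differs from $R_k^\eta(z,x)$ by at most the $\nu^\rho$-mass of two boxes. These do not depend on $\rho$, and they shrink to segments of lines through $z$ and $x$. Take $\rho=\rho(mu)$, divide by $m$, and let $m\to\infty$ and then $j\to\infty$. We find that, for $P_u$,
$$R^\eta_k(z,x)=\lim_j\bigl(L_{n-k}(\gamma_j\eta)-L_{n-k}(\gamma_j)\bigr).$$
So $P$ and $P'$ have the same $R$.

Put $\delta=K'-K$. Then $\delta(z,x)-\delta(z,x')$ is independent of $z$ when $x'\in\Gamma x$. By density of the orbits and tameness, this holds for all $x'\in Z$. Hence $\delta_k(z,x)$ is a function of $z$ plus a function of $x$. As $\delta_k(z,x)=\delta_{n-k}(x,z)$, we can write it as $\zeta_k(z)+\zeta_{n-k}(x)$, with $\zeta$ unique up to a constant. After rescaling, $K'=K$, and the equality of the functions $R$ gives $\beta'=\beta$. Each $\zeta(x)$ can be taken linear in finitely many values of $\delta$. So if $u'\to u$, we can arrange that $\Delta'\to\Delta$ pointwise.

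The function $H'_z(x,y)_{i,i+1}-H_z(x,y)_{i,i+1}$ of $(z,x,y)$ is now $\Gamma$-invariant. Modulo $\Gamma$, the triples are covered by finitely many products of three disjoint closed arcs. On such a product, lemma \ref{lem:box} bounds the change of the function, when one point moves, by the measure of the arc swept out. Here the measure is finite and depends only on $\mu$. So for every $\epsilon>0$ there are finitely many triples, independent of $u'$, such that every value is within $\epsilon$ of the value at one of them. The function is therefore bounded, and it tends to zero uniformly if it does so pointwise. The claims about the weights follow.
\end{proof}

\subsection{Averaging}

Put $\varphi_z=w'_z-w_z$ and $\psi_z=v'_z-v_z$ where the weights are finite. For $\theta\in[0,1]$ define
$$w^\theta_z=w_z+\theta\varphi_z,\qquad v^\theta_z=v_z+\theta\psi_z,$$
with the value $-\infty$ elsewhere. These are upper semicontinuous. Put $H^\theta_z=H[w^\theta_z]$ and $V^\theta_x=V[v^\theta_x]$, and define $W^\theta$ by (\ref{eq:W}) with the common function $K$. As $\varphi$ is bounded, $H^\theta_z(x,y)\in\cU$. The construction commutes with a simultaneous rescaling of $P$ and $P'$. Our aim is the analogue of (\ref{eq:flat}):
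\begin{equation}\label{eq:flattheta}
W^\theta_x(z,z')\,H^\theta_z(x,y)=H^\theta_{z'}(x,y)\,W^\theta_y(z,z').
\end{equation}
A rescaling multiplies the two sides by the same diagonal elements, so it does not affect their difference.

For a box $Q=I\times J$, let $\Sigma_i(Q)\subset J$ be the projection of the support of $\mu_i|_Q$. By lemma \ref{lem:weights}(2), $w_{z,i}$ is finite there. Let $\osc(Q)$ be the maximum over $i$ of the oscillation of $\varphi_{z,i}$ on $\Sigma_i(Q)$. Let $\at(Q)$ be the largest $|\mu|$-mass of a point of $Q$. By lemma \ref{lem:rec}, it also bounds the mass in $Q$ of every line.

\begin{lemma}\label{lem:error}
The two sides of (\ref{eq:flattheta}) differ by $O(\osc(Q)+\at(Q))$.
\end{lemma}

\begin{proof}
Normalize $Q$ and put $\epsilon=\osc(Q)+\at(Q)$. We first show that for every sub-box $Q_1=[z,z_1]\times[x,y_1]$
\begin{equation}\label{eq:mass}
\bigl(V^\theta_x(z,z_1)H^\theta_z(x,y_1)\bigr)_{E_k,E_k}=\mu_k(Q_1)+O(\epsilon).
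\end{equation}
The left side is convex in $\theta$ and equals $\mu_k(Q_1)$ for $\theta=0,1$. So it is at most $\mu_k(Q_1)$.

For the lower bound, subdivide both sides of $Q_1$, and take words which are sufficient for $P$ on each piece. Apply lemma \ref{lem:exchange}. At the nodes of the grid, $M$ is the mass of the corresponding sub-box. So the numbers $\kappa$ of index $i$ belonging to a cell of the grid add up to its $\mu_i$-mass. Erase the letters whose numbers $\kappa$ all vanish. Then $\mu_k(Q_1)$ is a sum of weights of fewer than $2n^2$ remaining letters, with as many $\sx_i$ as $\sy_i$ for each $i$. Each remaining letter of index $i$ lies on a side of a cell of positive $\mu_i$-mass.

Now let the mesh tend to zero and use semicontinuity. We obtain a term of the minor (\ref{eq:mass}) whose weight for $\theta=0$ is at least $\mu_k(Q_1)$, and whose letters of index $i$ lie in the two projections of the support of $\mu_i|_Q$. For each of its letters $\sy_i$, at a point $s$, choose $t$ with $(s,t)$ in that support. Lemma \ref{lem:weights}(2), applied to $P$ and to $P'$, gives $\psi_{x,i}(s)=-\varphi_{z,i}(t)+O(\at(Q))$. Pairing the letters $\sy_i$ with the letters $\sx_i$, we see that the weight of this term changes by $O(\epsilon)$ as $\theta$ varies. This proves (\ref{eq:mass}).

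Next let $\epsilon'>\epsilon$, and take a grid on $Q$ whose rows and columns have mass at most $\epsilon'$. Choose words which are sufficient for $v^\theta_x$ and $w^\theta_z$ on each piece, and also for $v^\theta_y$ on $I$ and $w^\theta_{z'}$ on $J$. Apply lemma \ref{lem:exchange} to $V^\theta_xH^\theta_z$. By (\ref{eq:mass}) and the monotonicity of $M$, the letter $(i,t)$ of $\tilde h$ has weight
$$w^\theta_{z,i}(t)-\alpha_i(\mu(I\times[x,t]))+O(\epsilon').$$
By lemma \ref{lem:weights}(1) for $P$ and $P'$, this is $w^\theta_{z',i}(t)+O(\epsilon')$. So $\tilde h=H^\theta_{z'}(x,y)+O(\epsilon')$, and in the same way $\tilde h^-=V^\theta_y(z,z')+O(\epsilon')$. By (\ref{eq:mass}) the diagonal factor is $D(-\mu(Q))+O(\epsilon)$.
\end{proof}

Fix $Q=I\times J$, and let $\sigma$ be the projection to $J$ of the restriction of $|\mu|$ to $Q$. We will cut $Q$ into thin strips $I\times J'$. The next two lemmas show that the errors on the strips are negligible.

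\begin{lemma}\label{lem:osc}
We have $\osc(I\times J')=O(\sigma(J'))$ for all $J'\subset J$. For $\sigma$-almost every $t$ which is not an atom, $\osc(I\times J')/\sigma(J')\to0$ as $J'$ shrinks to $t$.
\end{lemma}

\begin{proof}
Put $\Sigma=\Sigma_i(Q)$, a closed set, and note that $\Sigma_i(I\times J')\subset\Sigma\cap J'$. Let $t,t'\in\Sigma\cap J'$, and let $(s,t)\in Q$ be in the support of $\mu_i$. Lemma \ref{lem:weights}(2) for the box $I\times J'$, at the points $(s,t)$ and $(s,t')$, gives $w_{z,i}(t')-w_{z,i}(t)\leq O(\sigma(J'))$. The same holds with $t,t'$ exchanged, and for $P'$. Hence
$$|\varphi_{z,i}(t)-\varphi_{z,i}(t')|=O(\sigma([t,t']))\qquad\text{for } t<t'\text{ in }\Sigma,$$
which proves the first claim.

Put $p(t)=\sigma([x,t))+\frac12\sigma(\{t\})$. The estimate shows that $\varphi_{z,i}=\chi\circ p$ on $\Sigma$, for a Lipschitz function $\chi:\R\to\R$. The map $p$ sends the non-atomic part of $\sigma$ to a measure bounded by Lebesgue measure. So for almost every non-atom $t\in\Sigma$, the function $\chi$ is differentiable at $p(t)$, no other point has the same image under $p$, and no nontrivial element of $\Gamma$ fixes $t$.

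For such $t$, lemmas \ref{lem:rec} and \ref{lem:weights}(1) show that $\varphi_{z,i}(t)$ does not depend on $z$. Since $\beta=\beta'$, it follows that $\varphi_{z,i}$ is constant on the orbit $\Gamma t$. Apply lemma \ref{lem:rec} to $|\mu|$ and the countably many sets $I\times(\Sigma\cap J')$. It shows that almost every such $t$ is a limit of other points of $\Gamma t\cap\Sigma$. Hence $\chi'(p(t))=0$, and the oscillation on $\Sigma\cap J'$ is $o(\sigma(J'))$. If $t\notin\Sigma$, then $\Sigma\cap J'$ is eventually empty.
\end{proof}

\begin{lemma}\label{lem:atom}
Let $t$ be an atom of $\sigma$. As $y_1\uparrow t$ and $y_2\downarrow t$, the two sides of (\ref{eq:flattheta}) for the box $I\times[y_1,y_2]$ converge to the same limit.
\end{lemma}

\begin{proof}
The mass of $I\times\{t\}$ is carried by one point $(s,t)$, with $s,t\notin Z$. Put $\mu^0=\mu(\{(s,t)\})$. Rescale so that $K(z,\cdot)=0$ on $J$ and $K(z_1,y_1)\to0$ for all $z_1\in I\cap Z$. Then $K(z_1,y_2)$ tends to $0$ if $z_1<s$, and to $\mu^0$ if $z_1>s$.

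By lemma \ref{lem:weights}(1), $v_{y_1}$ and $v_{y_2}$ converge uniformly on $I$ to functions $v^-$ and $v^+$. Moreover $w_{z_1}(t)$ has one value $w$ for all $z_1<s$, and one value $\tilde w$ for all $z_1>s$. Both parts of the same lemma give
$$\begin{array}{lll}
v^+(s')=v^-(s'), & v^-(s')+w\leq0 & \text{for } s'<s,\\[2pt]
v^+(s')=v^-(s')-\alpha(\mu^0),\quad & v^-(s')+\tilde w\leq0\quad & \text{for } s'>s.
\end{array}$$
For the inequalities we use thin boxes around $(s',t)$ which avoid $(s,t)$. Take the limit of (\ref{eq:flat}) on $[z_1,z_2]\times[y_1,y_2]$, and then let $[z_1,z_2]$ shrink to $s$. This gives
$$f(v^-(s))\,e(w)=e(\tilde w)\,D(-\mu^0)\,f(v^+(s)).$$
All these relations hold for $P$ and for $P'$. So they hold for the averaged weights, the last one by lemma \ref{lem:idem}. For the rest of the proof the symbols denote the averaged weights.

The two limits in the statement are $V[v^-](I)\,e(w)$ and $e(\tilde w)D(-\mu^0)V[v^+](I)$. Take a word on $I$ which is sufficient for $v^-$ and $v^+$, and whose letters at $s$ multiply to $f(v^\pm(s))$. Move $e(w)$ to the left through it. By (\ref{eq:rules}) it commutes with the letters before $s$. At $s$ it becomes $e(\tilde w)D(-\mu^0)$. Then $e(\tilde w)$ commutes with the letters after $s$, and moving $D(-\mu^0)$ past them changes their weights from $v^-$ to $v^+$.
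\end{proof}

\begin{proposition}\label{prop:flat}
The identity (\ref{eq:flattheta}) holds for every box.
\end{proposition}

\begin{proof}
For $y_1\in J\cap Z$ put
$$\Pi(y_1)=H^\theta_{z'}(x,y_1)\,W^\theta_{y_1}(z,z')\,H^\theta_z(y_1,y),$$
where a factor over a degenerate arc is omitted. We must show that $\Pi(x)=\Pi(y)$. For $J'=[y_1,y_2]$, let $\omega(J')$ be the largest difference, in absolute value, between corresponding minors of $\Pi(y_1)$ and $\Pi(y_2)$. These two products are obtained by multiplying the two sides of (\ref{eq:flattheta}) for $I\times J'$ by the same outer factors. So lemmas \ref{lem:error} and \ref{lem:osc} give
$$\omega(J')=O\bigl(\osc(I\times J')+\at(I\times J')\bigr)=O(\sigma(J')).$$

Take nested subdivisions of $J$ with mesh tending to zero, and let $J_m(t)$ be the piece of the $m$-th one containing $t$. The functions $\omega(J_m(t))/\sigma(J_m(t))$ are uniformly bounded. They tend to zero at the atoms by lemma \ref{lem:atom}, since the outer factors converge monotonically. They also tend to zero at almost every other point. For the term $\osc$ this is lemma \ref{lem:osc}. The term $\at$ is bounded by the atomic part of $\sigma$, which has density zero at almost every non-atom. By dominated convergence, the sum of $\omega$ over the pieces tends to zero.
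\end{proof}

\subsection{Contraction of the fibre}

For $z\in Z$, let $P^\theta_z$ be the configuration on $Z$ defined by $K(z,\cdot)$ and $H^\theta_z$.

\begin{proposition}\label{prop:average}
Up to rescaling, $P^\theta_z$ does not depend on $z$, and it equals $P_{u^\theta}$ for a unique $u^\theta\in\Phi$.
\end{proposition}

\begin{proof}
Step 1) If $[z,z']\times J$ is a box, then $P^\theta_z$ and $P^\theta_{z'}$ agree on $J$. Indeed, let $y_0<\dots<y_l$ be points of $J\cap Z$. Lifting $W^\theta_{y_0}(z,z')$ and the $H^\theta_z(y_{j-1},y_j)$ to $\F$, we obtain a configuration on $\{z,z',y_0,\dots,y_l\}$ with these data and with the given values $K(z,y_j)$. Compare (\ref{eq:flat}) for this configuration with (\ref{eq:flattheta}). By lemma \ref{lem:absorb}(2) and induction on $j$, its elements $H_{z'}(y_{j-1},y_j)$ and $W_{y_j}$ are $H^\theta_{z'}(y_{j-1},y_j)$ and $W^\theta_{y_j}$. The diagonal of the latter shows that it has the given values $K(z',y_j)$. So on the points $y_j$ it agrees with both configurations.

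Step 2) Let $K^\theta(x,y)$ be computed in $P^\theta_z$, for any $z\notin[x,y]$, and put $d(x,y)=K(x,y)-K^\theta(x,y)$. By step 1 this is well defined, and it is $\Gamma$-invariant because $\beta=\beta'$. For $z<x<y<y'$, the mass of $[z,x]\times[y,y']$ in $P^\theta_z$ is
$$\mu([z,x]\times[y,y'])-d(x,y')+d(x,y),$$
and its coordinates are nonnegative. Letting $z\uparrow x$ gives $d(x,y')\leq d(x,y)$. The other endpoint is treated in the same way, so $d$ does not increase when the arc grows. Every arc can be moved into every other arc by $\Gamma$. Hence $d$ is constant.

Step 3) Let $z<y_0<\dots<y_l$, and let $z_0\in Z$ tend to $z$ from one side. By step 2, the box formed by the short arc between $z_0$ and $z$ and by $[y_0,y_l]$ has the same mass in $P^\theta_{z_0}$ as in $P$. This mass tends to zero. By lemma \ref{lem:box}(1), the elements $H_z(y_{j-1},y_j)$ of $P^\theta_{z_0}$ equal the $H^\theta_{z_0}(y_{j-1},y_j)$, up to a common diagonal conjugation and an error tending to zero. By lemma \ref{lem:weights}(1), these in turn equal the $H^\theta_z(y_{j-1},y_j)$ in the same sense. By step 1, the restriction of $P^\theta_{z_0}$ to $\{z,y_0,\dots,y_l\}$ is eventually constant. So it has the same ratios as the restriction of $P^\theta_z$.

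Thus the ratios on a finite set do not change when the base point crosses a point of the set. By step 1 they do not change when it moves between two consecutive points. This proves the independence of $z$.

Step 4) It follows that $P^\theta_z$ is equivariant. By step 2 it has the same $\mu$ as $P$, so it is tame. By lemma \ref{lem:tame} it is a rescaling of a unique $P_{u^\theta}$. The difference $H^\theta_z-H_z$ is uniformly bounded, and each $\Delta_{abc}$ is computed from $H_z$ and $K(z,\cdot)$ within a polygon with at most four vertices. So $\Delta^\theta-\Delta$ is uniformly bounded. The same is then true for $\beta$ and for $R$. By (\ref{eq:growth}), $L_{u^\theta}=L$.
\end{proof}

\begin{corollary}\label{cor:contr}
The set $\Phi$ is contractible.
\end{corollary}

\begin{proof}
Fix $u$ and consider the map $(u',\theta)\mapsto u^\theta$. A constant rescaling of $P'$ changes $P^\theta_z$ only by a rescaling, so the map is well defined. It is continuous by lemmas \ref{lem:same} and \ref{lem:tame}(2). By proposition \ref{prop:lpp}, $u^0=u$ and $u^1=u'$.
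\end{proof}

\section{The compactification}\label{sec:boundary}

\subsection{Boundary points}

A representation in $\Hit(\F)$ acts on the tropical projective space $FP^{n-1}(\F)$ of \cite{Al08}. Its vector valued length spectrum is $L_k(\gamma)=\tau(\lambda_1\cdots\lambda_k)$. By \cite[sec.~6.1]{Al08}, the translation length of $\gamma$ is $\tau(\lambda_1/\lambda_n)=L_1(\gamma)+L_{n-1}(\gamma)$. For $n=3$, let $X'=\Hit\cup Y'$ be the compactification defined like $X$ but with the Hilbert length $L_1+L_2$. This is the one considered in \cite{Al08}, and it is a quotient of $X$.

\begin{theorem}\label{teo:cone}
Let $\F=\R((\mathsf t^\R))$. Then $C(Y)=\{L_u:u\in\R^N\}$, and this is the set of all length spectra of representations in $\Hit(\F)$. For $n=3$, the cone over $Y'$ is the set of all translation length spectra of their actions on $FP^2(\F)$.
\end{theorem}

\begin{proof}
The first equality is corollary \ref{cor:map}. If $\tau$ sends the coordinates of a point of $\Hit(\F)$ to $u$, its length spectrum is $L_u$, because the traces are subtraction-free. Every $u$ occurs in this way. The last claim follows by applying $L\mapsto L_1+L_2$.
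\end{proof}

\subsection{The closed ball}

A compact subset of a manifold, possibly with boundary, is \textbf{cell-like} if it is contractible in each of its neighbourhoods. This property does not depend on the embedding. A proper surjection is cell-like if its fibres are.

We use the following results (see \cite[secs.~16 and 24]{Da86}). Let $\pi$ be a cell-like map from a manifold without boundary, of dimension at least $5$, onto a finite dimensional metric space $U$. Then every map of a $2$-disc to $U$ is a uniform limit of maps which lift through $\pi$. Say that $U$ has the \textbf{disjoint discs property} if any two such maps can be approximated by maps with disjoint images. In that case Edwards' theorem says that $\pi$ is a limit of homeomorphisms.

\begin{proposition}\label{prop:cell}
For every pants decomposition $\cP$, the map $\pi_\cP:\partial\mathbb B\to Y$ is cell-like. Moreover $\dim Y\leq N-1$.
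\end{proposition}

\begin{proof}
Let $U$ be an open neighbourhood in $X$ of a point $[L]\in Y$. By lemma \ref{lem:pants} and corollary \ref{cor:contr}, the fibre over $[L]$ is contractible for some decomposition $\cP'$. A neighbourhood of that fibre is then contractible in $\pi_{\cP'}^{-1}(U)$. We may take it of the form $\pi_{\cP'}^{-1}(U_0)$ with $U_0$ open. Removing the boundary sphere from an open subset of $\mathbb B$ is a homotopy equivalence. So $U_0\cap\Hit$ is contractible in $U\cap\Hit$.

This last statement does not involve $\cP'$. Pushing $\pi_\cP^{-1}([L])$ radially into $U_0\cap\Hit$, we see that it is contractible in $\pi_\cP^{-1}(U)$. These sets form a basis of its neighbourhoods.

Finally, $Y$ is the inverse limit of its images in $\mathbb P(\fa^{\Gamma_0})$, for large finite sets $\Gamma_0\subset\Gamma$. Since $u\mapsto L_u|_{\Gamma_0}$ is piecewise linear, these are polyhedra of dimension at most $N-1$.
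\end{proof}

\begin{lemma}\label{lem:ddp}
Every point $[L]\in Y$ has an open neighbourhood in $Y$ with the disjoint discs property.
\end{lemma}

\begin{proof}
The current $\nu_L$ has positive intersection with one of the two invariant laminations of a pseudo-Anosov map. Applying a large power of the map or of its inverse to any pants decomposition, we find $\cP=\{c_j\}$ with all $L(c_j)\neq0$. Choose $i_j$ with $\alpha_{i_j}(L(c_j))>0$.

Let $T_j$ be the Dehn twist about $c_j$, and let $d_j$ be a simple closed curve crossing $c_j$ and no other curve of $\cP$. By continuity of the intersection number, $|L(T_j^md_j)|\to\infty$. So after twisting $d_j$ we have $|L(T_j^{-1}d_j)|<|L(d_j)|$. These inequalities, together with $\alpha_{i_j}(L(c_j))>0$, define an open neighbourhood $U$ of $[L]$. Let $\tilde U\subset\R^N$ be the open cone over $\pi_\cP^{-1}(U)$. Consider the homogeneous piecewise linear map
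$$\Psi:\tilde U\to\R^{6g-6},\qquad \Psi(u)=\bigl(\alpha_{i_j}(L_u(c_j)),\ |L_u(d_j)|\bigr)_j .$$

On $\tilde U$, the function $\alpha_{i_j}(L_u(c_j))$ is the coordinate $r_{i_j}(c_j)$. The function $|L_u(d_j)|$ does not depend on the twist coordinates of the other curves. It is convex in the twist coordinates of $c_j$, because traces are Laurent polynomials in the bending parameters. At no point of $\tilde U$ is it minimal in these coordinates, because $T_j^{-1}$ is a bending along $c_j$ which decreases it. Hence on every full-dimensional linear piece its derivative in these coordinates is nonzero. It follows that $\Psi$ is given on each such piece by a surjective linear map.

Take two maps of the disc to $U$. After approximation they lift to piecewise linear maps $f_1,f_2$ with values in $\tilde U$. The image of $\Psi f_1$ lies in a finite union of linear subspaces of dimension at most $3$. The preimage of this union under $\Psi$ lies in finitely many subspaces of codimension at least $6g-9\geq3$. A generic small translate of $f_2$ misses them. Points of $\tilde U$ with the same image in $Y$ have proportional values of $\Psi$. So the two discs now have disjoint images in $U$.
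\end{proof}

\begin{theorem}\label{teo:ball}
Let $n\geq2$ and $g\geq2$. The Weyl chamber length compactification $X$ of the $PSL_n(\R)$ Hitchin component is homeomorphic to a closed ball of dimension $(2g-2)(n^2-1)$. The homeomorphism sends $\Hit$ to the interior and $Y$ to the boundary sphere.
\end{theorem}

\begin{proof}
Fix $\cP$, and let $\pi:\partial\mathbb B\to Y$ be the restriction of $\pi_\cP$. Note that $N-1\geq5$. By proposition \ref{prop:cell}, lemma \ref{lem:ddp} and Edwards' theorem, $Y$ is a manifold of dimension $N-1$. So $Y$ itself has the disjoint discs property, and $\pi$ is a uniform limit of homeomorphisms $h_j$. In particular $Y$ is a sphere.

The maps $h_{j+1}h_j^{-1}$ tend to the identity, and the homeomorphism group of $Y$ is locally contractible \cite{EK71}. So we can join the $h_j$, for large $j$, by a path of homeomorphisms $\pi_r$, $0\leq r<1$, which converges uniformly to $\pi_1=\pi$. View $\mathbb B$ as the unit ball. The map $r\xi\mapsto(r,\pi_r(\xi))$, for $\xi\in\partial\mathbb B$, is a continuous surjection onto the compact cone over $Y$, and it has the same fibres as $\pi_\cP$. Hence $X$ is homeomorphic to that cone, with $Y$ as its base.
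\end{proof}

\subsection{The Hilbert length}

For $n=3$ we have $L_2(\gamma)=L_1(\gamma^{-1})$. So $X'$ differs from $X$ only in that lengths are symmetrized. This is enough to change the answer.

\begin{proposition}\label{prop:hilbert}
For $n=3$, no homeomorphism of $X'$ with a closed ball sends $\Hit$ onto the interior.
\end{proposition}

\begin{proof}
Suppose there is one. Then each point of $Y'$ has arbitrarily small neighbourhoods whose intersection with $\Hit$ is contractible. As in proposition \ref{prop:cell}, the fibres of $\partial\mathbb B\to Y'$ are cell-like, hence acyclic for \v Cech cohomology.

Consider the duality $\rho\mapsto{}^t\rho^{-1}$. For three flags, with points $p_i$ and lines $\ell_i$, we have
$$\det(p_1,p_2,p_3)\det(\ell_1,\ell_2,\ell_3)=\ell_1(p_2)\ell_2(p_3)\ell_3(p_1)+\ell_2(p_1)\ell_3(p_2)\ell_1(p_3),$$
and the triple ratio $T$ is the quotient of the two terms. So duality inverts triple ratios, and it sends double ratios to monomials in double ratios and factors $1+T$. It also exchanges $r_1(c)$ and $r_2(c)$. Hence it is subtraction-free. Its tropicalization induces an involution of $\partial\mathbb B$ which preserves every fibre over $Y'$. By Smith theory \cite[ch.~III]{Br72}, every fibre contains a fixed point.

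The two triangle parameters of a pair of pants enter its boundary lengths only through their sum. So we can take one of them as an internal coordinate, and it vanishes at the fixed points. Thus $Y'$ is the image of an equator of $\partial\mathbb B$. As in proposition \ref{prop:cell} this gives $\dim Y'\leq N-2$, a contradiction.
\end{proof}

The homeomorphism of theorem \ref{teo:ball} comes from an approximation theorem and is not canonical. It would be interesting to describe the fibres of $\pi_\cP$ explicitly, and to relate the weights to the dual spaces of \cite{Re25}. For convex projective manifolds of dimension at least three there is no positive curve of flags, and our method does not apply.

\end{document}
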